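\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Ancient harmonic mean curvature flows]{Ancient solutions of the\\ harmonic mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed, strictly convex ancient solutions of the harmonic mean curvature flow in $\R^{n+1}$, $n\ge2$, assuming no symmetry, pinching or non-collapsing. We classify the solutions of Type II: each sweeps out the cylinder over a convex body in $\R^n$, and each convex body occurs exactly once. We show that every Type I solution other than the sphere collapses, backward in time, to a flat round ball, and that such solutions exist in all dimensions. In $\R^3$ we construct an infinite-dimensional family of them, some of which sweep out a half-space. Thus the Type I rigidity theorem and Wang's dichotomy, both valid for the mean curvature flow, fail for this flow.
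\end{abstract}

\maketitle

\section{Introduction}

Let $K_t\subset\R^{n+1}$ be convex bodies whose boundaries are smooth and have positive principal curvatures $\kappa_1,\dots,\kappa_n$. They form a \emph{solution} of the \emph{harmonic mean curvature flow} if
\begin{equation}
\frac{\partial X}{\partial t}=F\,N,\qquad F=\Big(\frac1{\kappa_1}+\dots+\frac1{\kappa_n}\Big)^{-1},\tag{HMCF}
\end{equation}
where $N$ is the inner normal. Every solution contracts to a round point, by Gage and Hamilton \cite{GH} if $n=1$ and by Andrews \cite{A1} if $n\ge2$. We are concerned with \emph{ancient} solutions, which exist for all negative times. Unless we say otherwise, they vanish at the origin at $t=0$. An ancient solution is of \emph{Type I} if $\diam K_t=O(\sqrt{|t|})$ as $t\to-\infty$, or equivalently if $\max F=O(|t|^{-1/2})$. Otherwise it is of \emph{Type II}. We say that it \emph{sweeps out} the set $\bigcup_tK_t$.

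For $n=1$ the HMCF is the curve shortening flow. Daskalopoulos, Hamilton and Sesum \cite{DHS} showed that in this case the circle is the only solution of Type I and the Angenent ovals are the only solutions of Type II. For the mean curvature flow in higher dimensions, Huisken and Sinestrari \cite{HS} proved that Type I solutions are spheres, and Wang \cite{W} proved that a convex ancient solution either sweeps out the whole space or stays in a slab. We refer to \cite{ADS,BL,BLT} for the classification results which followed. For fully nonlinear speeds, spheres are characterized by pinching conditions in \cite{LL,RS}, and solutions modelled on shrinking cylinders are constructed in \cite{LZ}. The result closest to ours is due to Choi, Choi and Daskalopoulos \cite{CCD}, who classified the ancient Gauss curvature flows asymptotic to a cylinder of bounded cross section.

However, the HMCF degenerates as soon as pinching is lost, and cylinders do not move at all. To our knowledge, both questions answered in \cite{DHS} have remained open for the HMCF when $n\ge2$:
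\begin{enumerate}
\item What are the ancient solutions of Type II?
\item Is the sphere the only ancient solution of Type I?
\end{enumerate}
We answer both of them. For a compact convex set $\Omega\subset\R^n$ with support function $h_\Omega$, define $a_\Omega$ by
\[
\frac1{a_\Omega}=\frac2{|S^n|}\int_{S^{n-1}}h_\Omega .
\]
Let $\mathfrak M$ be the class of non-zero, finite, positive Borel measures with compact support in the interval $(1-\sqrt2,\sqrt2-1)$.

\begin{main}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] After a rotation, an ancient solution of Type II sweeps out $\Int\Omega\times\R$ for some convex body $\Omega\subset\R^n$, and $\diam K_t/|t|\to2a_\Omega$ as $t\to-\infty$. For every convex body $\Omega\subset\R^n$ there is exactly one ancient solution which sweeps out $\Int\Omega\times\R$, up to translations in time and along the axis.
\item[(b)] If an ancient solution of Type I is not a shrinking sphere, then there is $k\in\{2,\dots,n\}$ such that every limit of $K_t/\sqrt{2|t|}$ as $t\to-\infty$ is the ball of radius $(k-1)^{-1/2}$ in a $k$-dimensional subspace. Such solutions exist for every $n$.
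\item[(c)] If $n=2$, then every $\mu\in\mathfrak M$ gives rise to a solution $K^\mu_t$ as in \emph{(b)}. Two of these are congruent only if their measures are equal or are mirror images. The solution sweeps out $\R^3$ if $\mu$ charges both $(-\infty,0]$ and $[0,\infty)$. It sweeps out a half-space if $\mu$ is supported in $(0,\infty)$.
\end{enumerate}
\end{main}

No regularity of $\Omega$ is required in (a). Parts (b) and (c) are not a complete list of the Type I solutions; in particular we do not claim that the family in (c) is exhaustive.

\smallskip
\noindent\emph{Sketch of the proof.} Our starting point is the work of Caputo and Daskalopoulos \cite{CD} on surfaces with flat sides (see also \cite{CDS}). They found that the boundary of a flat side moves on its own, by curve shortening. In a logarithmic coordinate, which puts the flat side at infinite distance, the rest of the surface is a perturbation of this motion governed by a uniformly parabolic equation. The exponent of the perturbation is free, since the flow does not improve it.

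We apply this picture at $t=-\infty$. Planar shadows of $K_t$ shrink no faster than by curve shortening, and this confines Type II solutions to cylinders. A flat side of a self-similar limit is itself self-similar, and this identifies the limits in (b). For (c) we perturb the doubly covered disc whose rim moves by curve shortening. If $y$ is a logarithmic coordinate for the slope, the two flat sides lie at $y=\pm\infty$ and the linearized flow is the heat equation. The free exponents are the numbers $\lambda$ in its positive ancient solutions
\begin{equation}\label{Q}
Q(y,\tau)=\int e^{\lambda y+\lambda^2\tau}\,d\mu(\lambda).
\end{equation}
Superposing exponentials in this way is an idea of Hamel and Nadirashvili \cite{HN} for the Fisher--KPP equation. A related construction for the Yamabe flow appears in \cite{DPKS}.

\smallskip
\emph{The paper is organized as follows.} Section \ref{global} rewrites the flow in terms of the support function. Sections \ref{two} and \ref{exist} treat the uniqueness and the existence of Type II solutions, and section \ref{flat} treats the limits of Type I solutions. The logarithmic coordinate is introduced in section \ref{local}, and the barriers near the disc are built in section \ref{disc}. Section \ref{proof} completes the proof of the Main Theorem.

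\section{Global change of coordinates}\label{global}

Let $S=S^n$, and let $h(x,t)=\max_{X\in K_t}\langle X,x\rangle$ for $x\in\R^{n+1}$. At $x\in S$ the eigenvalues of $D^2h$ are $0$ and the numbers $1/\kappa_i$. Hence the HMCF becomes
\begin{equation}\label{eq}
h_t=-v,\qquad v=\frac1{\Delta h}.
\end{equation}
Here $\Delta$ is the Euclidean Laplacian, which acts on $1$-homogeneous functions as $\Delta_S+n$ on $S$. The dimension does not appear in \eqref{eq}. Thus a body which moves by the HMCF inside a subspace is a degenerate solution in $\R^{n+1}$.

We recall the Harnack inequality of \cite{A2}. We have $v_t=v^2\Delta v$, and $\omega=v_t/v$ satisfies $\omega_t=v^2\Delta_S\omega+2v\langle\nabla v,\nabla\omega\rangle+2\omega^2$. So $\sqrt{t-t_1}\,v$ is non-decreasing on a solution which starts at $t_1$. On an ancient solution $h$ is therefore concave in $t$, and
\begin{equation}\label{harnack}
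v_t\ge0,\qquad v\le h/|t|,\qquad (h/|t|)_t\ge0 .
\end{equation}

For a compact convex set $K$ we put $V(K)=\fint_Sh_K\Delta h_K$, where $\Delta h_K$ is a measure. This is a constant multiple of the mean area of the two-dimensional projections of $K$; see \cite{S}. It is a continuous, monotone valuation which vanishes only on segments and points. Moreover $V(K)<V(K')$ if $K\subsetneq K'$ and $\dim K'\ge2$. By \eqref{eq} we have $\frac d{dt}V(K_t)=-2$, so that $V(K_t)=2|t|$ under our normalization. We will also use
\begin{equation}\label{cyl}
V(\Omega\times J)=V(\Omega)+|J|/a_\Omega
\end{equation}
for compact intervals $J$, and Green's formula on a hemisphere,
\begin{equation}\label{green}
\int_{S\cap\{\langle x,e\rangle>0\}}\frac{\langle x,e\rangle}{v}=\int_{S\cap e^\perp}h\qquad(e\in S).
\end{equation}

\begin{lemma}\label{rank}
Let $h$ be convex and $1$-homogeneous in $x$, and let it be a smooth solution of \eqref{eq} for $x\neq0$ on an open time interval. Then $h$ is the support function of a solution of the HMCF.
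\end{lemma}

\begin{proof}
The constant rank theorem of Bian and Guan \cite[Theorem 1.2]{BG} applies to smooth convex solutions of $h_t=G(D^2h)$ when $G$ is elliptic and $A\mapsto G(A^{-1})$ is convex. It states that the rank of $D^2h$ is constant in space. Our $G(A)=-1/\operatorname{tr}A$ qualifies, because the harmonic mean is concave.

The body defined by $h(\cdot,t)$ is not a point, and all its faces are points because $h$ is differentiable. So it has an interior point $X_0$. At a minimum of $h-\langle X_0,\cdot\rangle$ on $S$ the rank of $D^2h$ is $n$. Hence it is $n$ everywhere.
\end{proof}

\begin{lemma}[Compactness]\label{compact}
Let $h_j$ be solutions on $[t_j,t_0)$, $t_j\to-\infty$, which are uniformly bounded on compact subsets of $S\times(-\infty,t_0)$. Then a subsequence converges locally uniformly to a function $h$. Suppose that for each $(x,t)\in S\times(-\infty,t_0)$ there is $t'<t$ with $h(x,t')>h(x,t)$. Then the convergence is smooth and $h$ is an ancient solution.
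\end{lemma}

\begin{proof}
For $t'<t<t''<t_0$ and large $j$, the Harnack inequality gives
\[
\frac{h_j(x,t')-h_j(x,t)}{2(t-t')}\le v_j(x,t)\le2\,\frac{h_j(x,t)-h_j(x,t'')}{t''-t}.
\]
The upper bound and convexity give equicontinuity. Under the additional hypothesis, $v_j$ is also locally bounded below. Then $v_t=v^2(\Delta_S+n)v$ is uniformly parabolic, and the Krylov--Safonov and Schauder estimates bound all derivatives of $v_j$. Since $\Delta h_j=1/v_j$, the same holds for $h_j$. Now apply Lemma \ref{rank}.
\end{proof}

\section{Solutions of Type II}\label{two}

Let $K_t$ be ancient. We set $\ell(t)=\max_{K_t}|X|$ and $\eps(t)=|t|/\ell(t)^2$. The iteration in the next proof is modelled on that of Wang \cite{W}.

\begin{lemma}\label{gap}
There is $\eps_0(n)>0$ such that, if $\eps(t)\le\eps_0$ at some time, then $\lim_{t\to-\infty}\ell(t)/|t|>0$.
\end{lemma}

\begin{proof}
In this proof constants depend only on $n$. Fix a time $t$ at which $\eps$ is small, and choose $e\in S$ with $\ell e\in K_t$. Let $m$ be the largest distance of a point of $K_t$ from the axis $\R e$. Let $d$ be the same quantity for the section $K_t\cap e^\perp$.

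The body $K_t$ contains a triangle of area $\ell m/2$. Hence $\ell m\le C|t|$, that is, $m\le C\eps\ell$. On the hemisphere around $-e$ we have $v\le(h(-e)+m)/|t|$ by \eqref{harnack}. So \eqref{green} gives $m\,(h(-e)+m)\ge c|t|$. It follows that $h(-e)\ge c\ell$ and $m\ge c|t|/\ell$.

A point of $K_t$ with $\langle X,e\rangle\le0$ lies within $2d$ of the axis, as we see by joining it to $\ell e$. Any other point lies within $Cd$ of the axis, as we see by joining it to a point of height $-h(-e)$. Therefore
\begin{equation}\label{comparable}
d\asymp m\asymp|t|/\ell,\qquad \eps\asymp d^2/|t| .
\end{equation}

Since $\eps(2t)\le2\eps(t)$, the same holds for the quantities $e',m',d'$ at time $2t$. We claim that
\begin{equation}\label{step}
d\ge(1-C\sqrt\eps)\,d' .
\end{equation}
As $\ell e\in K_{2t}$, the lines $\R e$ and $\R e'$ make an angle at most $C\eps$. In particular $K_t$ reaches the heights $\pm c\ell$ in the direction $e'$. Take a unit vector $x\perp e'$ with $d'x\in K_{2t}$. For $|\zeta|<c\ell$ and $2t\le\sigma\le t$ let
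\[
u(\zeta,\sigma)=\max\{\langle X,x\rangle: X\in K_\sigma,\ \langle X,e'\rangle=\zeta\}=\min_s\,\big(h(x+se',\sigma)-s\zeta\big).
\]
This function describes the boundary of a planar shadow of $K_\sigma$. It satisfies
\[
u_\sigma=-1/\Delta h\ge-1/h_{e'e'}=u_{\zeta\zeta}.
\]
It is concave in $\zeta$ and $|u|\le m'$, so $|u_\zeta|\le Cd'/\ell$ for $|\zeta|\le c\ell/2$. We average the differential inequality over $|\zeta|\le\sqrt{|t|}$ and integrate in $\sigma$. This gives
\[
u(0,t)\ge u(0,2t)-C\sqrt{|t|}\,d'/\ell=(1-C\sqrt\eps)\,d' .
\]
So there is $X\in K_t\cap e'^\perp$ with $(1-C\sqrt\eps)d'\le|X|\le d'$. It satisfies $|\langle X,e\rangle|\le C\eps d'$. Moving $X$ by at most $C\eps d'$ toward one of the two ends of $K_t$ brings it into $e^\perp$. This proves \eqref{step}.

By \eqref{step}, doubling $t$ multiplies $d^2/|t|$ by at most $3/4$ as long as $\eps$ is small. If $\eps(t)\le\eps_0$ and $\eps_0$ is small enough, then \eqref{comparable} and induction give $\eps(2^it)\le C(3/4)^i\eps_0$ for all $i$. Using \eqref{step} again, we see that $d(2^it)$ is bounded. The lemma now follows from \eqref{comparable} and \eqref{harnack}.
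\end{proof}

From now on we write $x=(\xi,z)\in\R^n\times\R$ and $e=(0,1)$.

\begin{lemma}\label{asym}
After a rotation, a solution of Type II sweeps out $\Int\Omega\times\R$ for a convex body $\Omega$. With $a=a_\Omega$, we have $K_t/|t|\to[-a,a]e$, $v\ge a|z|$, and
\begin{equation}\label{exp}
0\le h_\Omega(\xi)-h(\xi,0,t)\le Ce^{-c|t|}\qquad(|\xi|=1).
\end{equation}
\end{lemma}

\begin{proof}
As $t\to-\infty$, the sets $K_t/|t|$ decrease to a set $I\ni0$ with $V(I)=0$. By Lemma \ref{gap}, $I\ne\{0\}$. So we may assume that $I=[-a_-,a_+]e$ with $a_++a_->0$. By concavity in $t$, the speed $v$ decreases to $h_I$. Monotone convergence in \eqref{green}, applied to $\pm e$, gives
\[
\frac{|S|}{2a_\pm}=\lim_{t\to-\infty}\int_{S\cap e^\perp}h .
\]
Hence the limit is finite and $a_+=a_-$. The projections of $K_t$ to $\R^n$ increase to a bounded set, whose closure $\Omega$ has $a_\Omega=a_\pm$. The set swept out is open and convex and contains the axis. So it is $\Int\Omega\times\R$.

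Fix a unit vector $\xi$ and a large $|t|$, and let $\gamma=h(\xi,0,t-1)-h(\xi,0,t)$. Since $h(\xi,\pm1,t)\ge a|t|$ and $h(\xi,0,t)\le C$, convexity gives
\[
2a|t|-C\le\int_{-1}^1h_{zz}(\xi,z,t)\,dz\le\int_{-1}^1\frac{dz}{v(\xi,z,t)} .
\]
In addition to $v\ge a|z|$, we have
\[
v(\xi,z,t)\ge h(\xi,z,t-1)-h(\xi,z,t)\ge\gamma-C|t||z| .
\]
We split the last integral at $|z|=\gamma/(2C|t|)$ and find that it is at most $C+\frac2a\log(C|t|/\gamma)$. Thus $\gamma\le C|t|e^{-a^2|t|}$. Summation over the times $t,t-1,\dots$ gives \eqref{exp}.
\end{proof}

\begin{theorem}[Uniqueness]\label{unique}
Two solutions of Type II which sweep out the same cylinder and vanish at the same time, possibly at different points, differ by a translation along the axis.
\end{theorem}

\begin{proof}
The difference $\phi=h_1-h_2$ solves $\phi_t=v_1v_2\Delta\phi$. As in the $H^{-1}$ contraction for nonlinear diffusion equations,
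\begin{equation}\label{mono}
\frac d{dt}\int_S\phi\,\Delta\phi=2\int_Sv_1v_2(\Delta\phi)^2\ge0 .
\end{equation}
We have $\int_S|\Delta\phi|\le\int_S\Delta(h_1+h_2)=n\int_S(h_1+h_2)$. This bound tends to zero as $t\to0$, and hence so does $\int_S\phi\Delta\phi$.

As $t\to-\infty$ the same bound is $O(|t|)$. By \eqref{exp}, $|\phi|\le Ce^{-c|t|}+C|t||z|$ on $S$. By $v_i\ge a|z|$, \eqref{green} and \eqref{exp},
\[
\int_S|z\,\Delta\phi|\le\sum_{i=1}^2\int_S\Big(\frac1a-\frac{|z|}{v_i}\Big)=2\sum_{i=1}^2\int_{S\cap e^\perp}(h_\Omega-h_i)\le Ce^{-c|t|}.
\]
So $\int_S\phi\Delta\phi$ also tends to zero as $t\to-\infty$. By \eqref{mono}, $\Delta\phi=0$ and $\phi_t=0$. Thus $\phi$ is a fixed linear function, and by \eqref{exp} it vanishes on $e^\perp$.
\end{proof}

\section{Translating solutions and existence in a cylinder}\label{exist}

Let $\Omega\subset\R^n$ be a convex body with $0\in\Int\Omega$, and let $a=a_\Omega$. Let
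\[
\mathcal P_z(\eta)=\frac{2}{|S^n|}\,\frac{z}{(z^2+|\eta|^2)^{(n+1)/2}}
\]
be the Poisson kernel. For $z\ge0$ we define
\[
g(\xi,z)=\int_{\R^n}\big[h_\Omega(\xi+z\eta)-z\,h_\Omega(\eta)\big]\,\mathcal P_1(\eta)\,d\eta .
\]
The bracket is bounded by $C|\xi|$. So $g$ is continuous and $1$-homogeneous, with $g(\xi,0)=h_\Omega(\xi)$ and $g(0,z)=0$.

\begin{lemma}\label{trans}
For $z>0$ we have $\Delta g=1/(az)$. For $|\xi|=1$,
\begin{equation}\label{gb}
h_\Omega(\xi)-g(\xi,z)\le Cz\log(2+1/z),\qquad\lim_{z\downarrow0}\frac{h_\Omega(\xi)-g(\xi,z)}z=+\infty .
\end{equation}
\end{lemma}

\begin{proof}
We truncate the integral to a large ball and change variables. The error caused by shifting the ball tends to zero, and we obtain
\[
g(\xi,z)=\int\big[\mathcal P_z(\eta-\xi)-\mathcal P_z(\eta)\big]h_\Omega(\eta)\,d\eta .
\]
The Poisson kernel is harmonic, so $\Delta g=\int h_\Omega\,\Delta_\eta\mathcal P_z\,d\eta$. It is also radial, so we may replace $h_\Omega$ here by its spherical mean. Integration by parts gives
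\[
\Delta g=\Big(\fint_{S^{n-1}}h_\Omega\Big)\int\frac{n-1}{|\eta|}\,\mathcal P_z\,d\eta=\frac1{az}\int_0^\infty\frac{(n-1)s^{n-2}\,ds}{(1+s^2)^{(n+1)/2}}=\frac1{az}.
\]

Next, $(h_\Omega-g)/z$ is the integral against $\mathcal P_1$ of
\[
h_\Omega(\eta)-\frac{h_\Omega(\xi+z\eta)-h_\Omega(\xi)}z .
\]
This expression lies between $0$ and $C\min(|\eta|,1/z)$, which gives the first bound. As $z\downarrow0$ it increases to $h_\Omega-h_\Gamma$, where $\Gamma$ is the face of $\Omega$ with normal $\xi$. This limit is non-negative, $1$-homogeneous and not identically zero. Hence its integral against $\mathcal P_1$ is infinite.
\end{proof}

Thus $\bar h=g(\xi,|z|)+a|t||z|$ solves \eqref{eq} for $z\ne0$ and $t<0$. It describes two translating solutions which move toward each other. As in \cite{CCD}, we use their intersection as an outer barrier.

\begin{theorem}[Existence]\label{existence}
There is an ancient solution which sweeps out $\Int\Omega\times\R$.
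\end{theorem}

\begin{proof}
Let
\[
B_t=\{X:\langle X,x\rangle\le\bar h(x,t)\text{ for all }x\}\subset\Omega\times[-a|t|,a|t|].
\]
By the first bound in \eqref{gb}, the sections of $B_t$ at the heights $\pm(a|t|-s)$ contain $(1-Ce^{-cs})\Omega$ whenever $s_0\le s\le a|t|$. We cut this part of $B_t$ into horizontal slabs of unit height. Since $V$ is a valuation, its value on the union of the slabs is the sum over the slabs minus the sum over the cuts. Each cut lies in a copy of $\Omega$. By \eqref{cyl}, a slab together with one cut contributes at least $1/a-Ce^{-cs}$. Therefore $V(B_t)\ge2|t|-C$.

Choose smooth bodies $K^j\subset B_{-j}$ of positive curvature with $V(K^j)\ge2j-C_0$. Let $K^j_t$ be their evolutions, starting at $t=-j$. They exist for $t<-C_0/2$, and $V(K^j_t)\ge2|t|-C_0$. On the equator we have $h_j\le h_\Omega=\bar h$. On each hemisphere $\phi=h_j-\bar h$ solves $\phi_t=a|z|v_j(\Delta_S+n)\phi$. By the maximum principle, $K^j_t\subset B_t$.

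Let $K_t\subset B_t$ be a limit as in Lemma \ref{compact}. Let $J_t$ be its projection to the axis, and let $\Omega'\subset\Omega$ be the closure of the union of its projections to $\R^n$. By \eqref{cyl},
\[
2|t|-C_0\le V(\Omega')+|J_t|/a_{\Omega'},\qquad J_t\subset[-a|t|,a|t|].
\]
This forces $a_{\Omega'}=a$, hence $\Omega'=\Omega$, and also $|J_t|\ge2a|t|-C$. So as $t\to-\infty$ we have $h\to\infty$ for $z\neq0$, and $h\to h_\Omega$ for $z=0$. On the other hand, for fixed $t$, $|\xi|=1$ and small $z>0$, convexity and the second part of \eqref{gb} give
\[
h(\xi,0,t)\le\tfrac12\big(h(\xi,z,t)+h(\xi,-z,t)\big)\le g(\xi,z)+a|t|z<h_\Omega(\xi).
\]
Thus the hypothesis of Lemma \ref{compact} holds at every point, and $K_t$ is the desired solution.
\end{proof}

\section{Flat limits of Type I solutions}\label{flat}

\begin{lemma}\label{shrinker}
Let $K\ni0$ be a compact convex set whose support function satisfies $H\Delta H=1$ in the sense of measures on $\R^{n+1}$. Then $K$ is the ball of radius $(k-1)^{-1/2}$ about the origin in a subspace of some dimension $k\ge2$.
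\end{lemma}

\begin{proof}
Since $V(K)=1$, the span $E$ of $K$ has dimension $k\ge2$. The function $H$ depends only on the component in $E$, and it solves the same equation there.

Suppose that $H(x_0)=0$ for some $x_0\in E\setminus\{0\}$. The translates $H(jx_0+\cdot)$ solve the equation. They converge locally uniformly to the support function of the flat side $\Gamma=K\cap x_0^\perp$, which therefore solves it as well. Then $V(\Gamma)=1=V(K)$ although $\Gamma\subsetneq K$, a contradiction.

So $H$ is positive on $E\setminus\{0\}$, and it is smooth there by elliptic regularity. By Lemma \ref{rank}, $\sqrt{2|t|}\,K$ is a solution of the HMCF in $E$. It becomes round by \cite{A1,GH}, so $K$ is a ball. The equation determines its center and its radius.
\end{proof}

\begin{theorem}\label{limits}
For a solution of Type I there is $k\in\{2,\dots,n+1\}$ such that every limit of $K_t/\sqrt{2|t|}$ as $t\to-\infty$ is a $k$-dimensional ball as in Lemma \ref{shrinker}. If $k=n+1$, the solution is a shrinking sphere.
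\end{theorem}

\begin{proof}
We use the entropy $\mathcal N(t)=\fint_S\log(h/\sqrt{2|t|})$; compare \cite{A3}. The function $f=h\Delta h/(2|t|)$ has mean one on $S$. Hence
\[
-2|t|\,\mathcal N'=\fint_S\Big(\frac1f-1\Big)=\fint_S\frac{(f-1)^2}f\ge\Big(\fint_S|f-1|\Big)^2 .
\]
By the Type I condition $\mathcal N$ is bounded above. So the right side is integrable against $dt/|t|$ near $-\infty$.

Given $t_j\to-\infty$, we can therefore find $t_j'$ with $t_j'/t_j\to1$ and $f(\cdot,t_j')\to1$ in $L^1(S)$. By \eqref{harnack} the two sequences give the same rescaled limits. The support functions converge locally uniformly and their Laplacians converge weakly, so Lemma \ref{shrinker} applies to each limit. The set of limits is connected, so $k$ is the same for all of them.

If $k=n+1$, then $\mathcal N\to-\frac12\log n$ as $t\to-\infty$. By \cite{A1} it has the same limit as $t\to0$. Hence $f\equiv1$, and every $K_t$ is a ball.
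\end{proof}

\section{Logarithmic coordinates near the flat sides}\label{local}

Let $K_t$ be invariant under rotations about the $z$-axis. We evaluate $h$ at $x=(\xi,\sinh y)$ with $|\xi|=1$. The two vertical normals then correspond to $y=\pm\infty$. We write $Dh=(r\xi,Z)$ for the point with outer normal $x/|x|$, and we set
\[
q=Z_y,\qquad\rho=\frac{q\cosh y}r,\qquad\theta=\frac\rho{n-1+\rho},\qquad T=\tanh y,\qquad R=r|_{y=0}.
\]
The principal radii are $r\cosh y$, with multiplicity $n-1$, and $\rho\,r\cosh y$. So $\rho\equiv1$ for a sphere, and $\rho\equiv0$ for a flat ball. The poles are umbilic, so $\rho\to1$ as $|y|\to\infty$. We have $r_y=-q\sinh y=-\rho Tr$. Hence $r\le R$ and
\begin{equation}\label{radius}
r\cosh y=R\exp\int_0^y(1-\rho)T .
\end{equation}

Let $w=v(\xi,\sinh y)=((n-1)r+q\cosh y)^{-1}$. Differentiating \eqref{eq} gives $Z_t=-w_y/\cosh y$ and $r_t=-w+Tw_y$. The first of these equations reads
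\begin{equation}\label{Z}
Z_t=w^2\big(Z_{yy}-(n-2)TZ_y\big).
\end{equation}
Together they give $r\rho_t=-w_{yy}+(1-\rho)Tw_y+\rho w$. We substitute $\rho rw=\theta$ and $rw_y=T\theta-\theta_y/(n-1)$, and obtain
\begin{equation}\label{rho}
r^2\rho_t=\mathcal F[\theta]:=\frac{\theta_{yy}-(n-2\rho)T\theta_y}{n-1}+2(1-\rho)T^2\theta .
\end{equation}
By the maximum principle the inequality $\rho\le1$ is preserved. When it holds, we have
\begin{equation}\label{oblate}
q\cosh y\le R,\qquad w\ge\frac1{nR},\qquad\int_\R q\,dy\le\pi R .
\end{equation}
The last integral is the thickness of $K_t$ along the axis.

\begin{theorem}\label{alln}
For every $n\ge2$ there is an ancient solution of Type I which is not a shrinking sphere.
\end{theorem}

\begin{proof}
Consider the ellipsoid with semi-axes $j,\dots,j,1$, for $j>2$. It has $\rho\le1$. Its evolution becomes round, so at some time $h(e)=R/2$. We rescale so that this time is $-1$ and the solution vanishes at $t=0$. By \eqref{oblate} and $V=2|t|$ we have $R\asymp\diam K_t\asymp\sqrt{|t|}$, uniformly in $j$. At the initial time $t_j$ we have $R=j\,h(e,t_j)\ge j\,h(e,-1)\ge cj$. So $t_j\to-\infty$. Let $h$ be a limit as in Lemma \ref{compact}.

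We claim that $h(e,t)\to\infty$ as $t\to-\infty$. Fix $t'<-1$. For the $j$-th solution put
\[
s(t)=\int_{t'}^t(nR)^{-2}\,dt\ge c\log(t'/t).
\]
On $y>0$ the function $\erf(y/\sqrt{4s})$ is increasing and concave. By \eqref{oblate} it is a supersolution of \eqref{Z}. Since $Z=0$ at $y=0$ by symmetry, we obtain
\[
0\le Z_j(y,-1)\le h_j(e,t')\,\erf\big(y/\sqrt{4c\log|t'|}\big)\qquad(y\ge0).
\]
Suppose that $h(e,\cdot)$ is bounded. Letting $j\to\infty$ and then $t'\to-\infty$, we find that $h(\xi,z,-1)$ does not depend on $z$. This contradicts $h(e,-1)=R/2>0$, and the claim follows.

Thus $h\to\infty$ at every point of $S$. By Lemma \ref{compact} the limit is an ancient solution. It is of Type I, and it is not round at $t=-1$.
\end{proof}

\section{The degenerate equation near the disc}\label{disc}

Now let $n=2$. We use $\tau=-\log R$ as the time variable, and we put $\rho_0=\rho|_{y=0}=e^\tau q|_{y=0}$. Then $dt/d\tau=(1+\rho_0)R^2$. Differentiating \eqref{Z} gives
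\begin{equation}\label{q}
q_\tau=\alpha\Big(q_{yy}-\frac{2e^\tau\cosh y}{D[q]}\,q_y^2\Big),\qquad\alpha=\frac{1+\rho_0}{D[q]^2},
\end{equation}
where $D[q]=1/(Rw)$ is given by
\begin{equation}\label{D}
D[q]=1+e^\tau\Big(q\cosh y-\int_0^yq\sinh\Big)=1+e^\tau\Big(q|_{y=0}+\int_0^yq_y\cosh\Big).
\end{equation}

Fix $\mu\in\mathfrak M$, supported in $[-b,b]$ with $0<b<\sqrt2-1$. Thus $b^2+2b<1$. Let $Q$ be given by \eqref{Q}. The size of the nonlinear terms is measured by
\[
p=e^\tau Q\cosh y .
\]
Since $|Q_y|\le bQ$, we have
\begin{equation}\label{p}
p(y',\tau)\le2e^{-(1-b)|y-y'|}\,p(y,\tau)\qquad\text{for $y'$ between $0$ and $y$}.
\end{equation}

Choose a smooth non-decreasing function $\chi(s)\le\min(s,1)$ which equals $s$ on $[0,\frac12]$ and $1$ on $[2,\infty)$. We prescribe $R=e^j$ and $\rho=\chi(p)$ at $\tau=-j$. By \eqref{radius} this defines a smooth, strictly convex surface with spherical caps at the poles. Its evolution exists for all $\tau\ge-j$ and satisfies $\rho\le1$. By \eqref{p},
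\begin{equation}\label{init}
1-C\min(p,1)\le q/Q\le1\qquad\text{at }\tau=-j .
\end{equation}
All constants below are independent of $j$.

\begin{lemma}\label{barrier}
There are $\delta>0$ and $\tau_0<0$ such that $|q/Q-1|\le Cp^\delta$ wherever $p\le1$ and $-j\le\tau\le\tau_0$.
\end{lemma}

\begin{proof}
\emph{The corrector.} Write $Q=Q_++Q_-$, where the two terms come from $\lambda\ge0$ and $\lambda<0$. Choose $0<\delta<\frac34$ with $(1+\delta)(b^2+2b)<1-\delta$. Let $W=W^++W^-$, where
\[
W^\pm=Q_\pm\,(e^{\tau\pm y}Q_\pm)^\delta+Q_\mp\,(e^{\tau\pm y}Q_\mp)^{3/4}.
\]
If $U>0$ solves the heat equation and $\nu=U_y/U$, then $\Phi=U(e^{\tau+y}U)^\gamma$ satisfies
\[
\frac{\Phi_\tau-\Phi_{yy}}\Phi=\gamma\big[1-\gamma-(1+\gamma)(\nu^2+2\nu)\big],\qquad\frac{\Phi_y}\Phi=\gamma+(1+\gamma)\nu .
\]
Both expressions have positive lower bounds if $\gamma=\delta$ and $0\le\nu\le b$. The same is true if $\gamma=\frac34$ and $-b\le\nu\le0$, because $b<\frac37$. The functions $Q_\pm$ are log-convex in $y$. Using also the reflection $y\mapsto-y$, we get
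\begin{equation}\label{W1}
W_\tau-W_{yy}\ge cW,\qquad0\le W_{yy}\le CW,\qquad0\le\pm W^\pm_y\le CW^\pm .
\end{equation}
Directly from the definition we have, for $\tau\le0$,
\begin{equation}\label{W2}
\begin{gathered}
W\ge cQ\min(p,1),\qquad W\le CQp^\delta\ \text{ if }p\le1,\\
W^\mp\le Ce^{\delta\tau}Q\ \text{ if }\pm y\ge0 .
\end{gathered}
\end{equation}

\emph{The upper barrier.} Let $\bar q=Q+AW$ with $A$ large, and choose $\tau_0$ with $Ae^{\delta\tau_0}\le1$. We have $q<\bar q$ initially by \eqref{init}, and for large $|y|$ by \eqref{oblate}. Suppose that $q$ first touches $\bar q$ at a point $(y,\tau)$ with $\tau\le\tau_0$. We treat the case $y\ge0$, the other being symmetric. In this step the constants do not depend on $A$.

At the touching point, \eqref{oblate} and \eqref{W2} give $1\ge e^\tau\bar q\cosh y\ge cA\,p\min(p,1)$. So $p\le CA^{-1/2}$. On $[0,y]$ we have $\bar q_y\ge Q_y+AW_y^-\ge-CQ$. The two forms of \eqref{D}, together with \eqref{p}, now show that
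\[
D[q]\ge D[\bar q]\ge1-Cp
\]
at the touching point. Also $\rho_0\le e^\tau\bar q(0,\tau)\le Cp$. Hence $\alpha\le1+Cp$. Since $\bar q_{yy}\ge0$, equation \eqref{q} gives $\bar q_\tau\le(1+Cp)\bar q_{yy}$. By \eqref{W1} and \eqref{W2},
\[
cAW\le Cp\,(Q+AW)\le C(1+A^{1/2})W .
\]
This is false for large $A$. We fix such an $A$, and from now on constants may depend on it.

\emph{The lower barrier.} Let $\underline q=Q-A'W$ with $A'$ large. Then $\underline q<q$ initially, and $\underline q<0$ where $p\ge1$. At a first touching point $\underline q$ is positive. So $A'W\le Q$ and $p\le C/A'$ there. By \eqref{p}, \eqref{W2} and the upper barrier, $q\le CQ$ between $0$ and $y$. It follows that $|D[q]-1|+|\alpha-1|\le Cp$. Moreover $|\underline q_y|+|\underline q_{yy}|\le CQ$. Therefore \eqref{q} gives
\[
-cA'W\ge\underline q_\tau-\underline q_{yy}\ge-CpQ\ge-CW,
\]
which is false for large $A'$.

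Thus $|q-Q|\le CW$, and the lemma follows from \eqref{W2}.
\end{proof}

The next estimate prevents flat sides from surviving in the limit $j\to\infty$.

\begin{lemma}\label{pole}
After decreasing $\tau_0$, there is $\sigma>0$ such that, for $-j\le\tau\le\tau_0$,
\[
\rho\asymp\min(p,1),\qquad1-\rho\le Cp^{-\sigma}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{barrier} and \eqref{p}, $r/R=1-O(p)$ and $\rho/p=1+O(p^\delta)$ for small $p$. So there is $p_0\le\frac12$ such that $p/2\le\theta\le\rho\le2p$ on $\{p\le p_0\}$. We decrease $\tau_0$ so that $|y|\ge1$ on $\{p\ge p_0\}$. On this last set consider
\[
\underline\theta=\frac\beta2\,\frac{\Lambda}{1+\Lambda},\qquad\Lambda=\frac{p_0}2\,p^\sigma,\qquad\underline\rho=\frac{\underline\theta}{1-\underline\theta},
\]
where $\beta,\sigma\in(0,1)$. We have $\underline\theta<\theta$ initially, on $\{p=p_0\}$, and for large $|y|$.

The derivatives $\partial_y$, $\partial_y^2$ and $\partial_\tau$ of $\log p$ are bounded. Hence
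\[
|\underline\theta_y|+|\underline\theta_{yy}|+|\underline\rho_\tau|\le C\sigma\,\frac{\underline\theta}{1+\Lambda},\qquad\text{while}\qquad1-\underline\rho\ge1-2\underline\theta\ge\frac1{1+\Lambda}.
\]
For small $\sigma$, independent of $\beta$, this gives $\mathcal F[\underline\theta]>|\underline\rho_\tau|$. By \eqref{rho} we have $\rho_\tau=(1+\rho_0)(R/r)^2\mathcal F[\theta]$, and the factor in front of $\mathcal F$ is at least one. So $\theta$ cannot touch $\underline\theta$ from above. Letting $\beta\to1$ proves the lemma.
\end{proof}

\section{The proof of the Main Theorem}\label{proof}

\emph{Parts (a) and (b).} By Theorem \ref{limits}, a solution of Type I cannot stay in a cylinder of bounded cross section. Part (a) therefore follows from Lemma \ref{asym} and Theorems \ref{unique} and \ref{existence}. Part (b) follows from Theorems \ref{limits} and \ref{alln}.

\smallskip
\emph{Part (c): existence.} We translate the solutions of section \ref{disc} so that $\tau=\tau_0$ occurs at the same time for all $j$, and so that the bodies contain the origin at that time. Note that $e^{-2\tau}\le dt/d\tau\le2e^{-2\tau}$. By Lemma \ref{pole}, \eqref{radius} and \eqref{p}, both principal radii are bounded above and below on compact time intervals, uniformly in $j$. Lemma \ref{compact} gives an ancient solution $K_t^\mu$, which still satisfies Lemmas \ref{barrier} and \ref{pole}.

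We have $R\asymp\sqrt{|t|}$ as $t\to-\infty$, so this solution is of Type I by \eqref{oblate}. Its thickness is at most
\[
CR\int_\R\frac{\min(p,1)}{\cosh y}\,dy=o(R).
\]
Hence it is not a sphere.

\smallskip
\emph{The solution determines the measure.} Fix $b'$ with $b<b'<\sqrt2-1$. On the cone $|y|\le2b'|\tau|$ we have
\[
\log p\le C+|\tau|\max_{\lambda\ge0}\big(2b'(1+\lambda)-1-\lambda^2\big)=C-(1-2b'-b'^2)|\tau| .
\]
By Lemma \ref{barrier}, $q/Q\to1$ uniformly on this cone as $\tau\to-\infty$.

Congruent solutions have the same function $q(y,\tau)$, up to the reflection $y\mapsto-y$. Suppose that $\mu_1$ and $\mu_2$ give the same $q$, and choose $b$ to serve both. Then $Q_1/Q_2\to1$ uniformly on the cone. For every $s>0$,
\[
Q_i(y,0)=\int_\R\frac{e^{-(y-y')^2/4s}}{\sqrt{4\pi s}}\,Q_i(y',-s)\,dy' .
\]
Each exponent $\lambda$ contributes to the integrand $e^{\lambda y}$ times a Gaussian density of mean $y+2\lambda s$ and variance $2s$. So the part of the integral over $|y'|>2b's$ tends to zero as $s\to\infty$. Hence $Q_1(\cdot,0)=Q_2(\cdot,0)$, and $\mu_1=\mu_2$.

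\smallskip
\emph{The set swept out.} This set is open, convex and rotationally symmetric, and it contains arbitrarily large horizontal discs. So it has the form $\R^2\times(Z_-,Z_+)$, where $Z_\pm$ are the limiting heights of the two poles.

For very negative $\tau$ define $Y_\pm>0$ by $p(\pm Y_\pm,\tau)=1$. The estimate on the cone shows that $Y_\pm\ge b|\tau|$. By Lemma \ref{pole}, \eqref{p} and \eqref{radius}, the radius of curvature at the corresponding pole is comparable to $Re^{Y_\pm}$. Therefore
\[
\Big|\frac d{d\tau}Z(\pm\infty,\tau)\Big|\asymp\frac{R^2}{Re^{Y_\pm}}=e^{-\tau-Y_\pm}\asymp Q(\pm Y_\pm,\tau).
\]

For $0\le\lambda\le b$ we have $\lambda Y_++\lambda^2\tau\ge0$. So $Q(Y_+,\tau)\ge\mu([0,b])$, and $Z_+=+\infty$ if $\mu$ charges $[0,\infty)$. In the same way, $Z_-=-\infty$ if $\mu$ charges $(-\infty,0]$.

Finally, suppose that $\mu$ is supported in $[\lambda_1,b]$ with $\lambda_1>0$. Then $Q(-Y_-,\tau)\le Ce^{\lambda_1^2\tau}$, which is integrable near $\tau=-\infty$. Hence $Z_-$ is finite, and the solution sweeps out a half-space. \qed

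\end{document}
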